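\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}
\usepackage{cleveref}

\newcommand{\rr}{\mathbb R}
\newcommand{\qq}{\mathbb Q}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Three-Dimensional Art Galleries Can Require Quadratically Many Guards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of growth in the three-dimensional art gallery theorem: the worst-case number of point guards for a polyhedron with $n$ edges is $\Theta(n^2)$.

The upper bound follows from Chazelle's convex decomposition (1984). The best lower bound has been $\Omega(n^{3/2})$, from an example of Seidel in O'Rourke's 1987 monograph. We construct polyhedra that need $\Omega(n^2)$ guards. They are homeomorphic to a ball and have integer coordinates of polynomial magnitude, and the bound survives small perturbations. Since $O(n)$ guards always suffice to see the walls, this settles the worst case for all nine standard variants of the problem in three dimensions.

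The construction also gives a superquadratic lower bound in higher dimensions, namely $\Omega(n^{3-1/(k+1)})$ in dimension $4k+3$. In the other direction, we show that in three dimensions $O(n^{3/2})$ guards can see everything except a set whose volume is any fixed fraction of that of the convex hull.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Art gallery theorems}

Two points of a closed region $P$ \emph{see} each other if the segment joining them lies in $P$. A set of points, called \emph{guards}, \emph{guards} $P$ if each point of $P$ sees at least one of them. Klee asked how many guards a simple polygon with $n$ vertices can require, and Chv\'atal \cite{Chvatal} proved that the answer is $\lfloor n/3\rfloor$. This is the \emph{art gallery theorem}.

Finding the minimum number of guards for a given polygon is much harder. Lee and Lin \cite{LeeLin} proved NP-hardness, and Abrahamsen, Adamaszek and Miltzow \cite{AAM} proved $\exists\rr$-completeness. Stade \cite{Stade} showed that the problem stays $\exists\rr$-complete when only the walls have to be seen, and later \cite{StadeNP} that it falls into NP if the guards are also confined to the walls. In the plane, then, both the worst-case number of guards and the complexity of the standard variants are known. In three dimensions, Klee's original question has been open even up to the exponent.

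\subsection{Galleries in three dimensions}

A \emph{polyhedron} is a compact connected three-dimensional region in $\rr^3$ whose boundary is a closed surface made of finitely many planar polygons, possibly with holes. We measure its size by the number $n$ of edges. For a polyhedron homeomorphic to a ball, this is proportional to the number of vertices. An edge is \emph{reflex} if its interior dihedral angle exceeds $\pi$.

One guard can see all of a convex set, so the following result gives an upper bound of $O(n^2)$ guards.

\begin{theorem}[Chazelle \cite{Chazelle}]\label{thm:chazelle}
A polyhedron with $r$ reflex edges can be partitioned into at most $(r^2+r+2)/2$ convex polyhedra.
\end{theorem}

Chazelle also showed that $\Omega(n^2)$ convex pieces are sometimes necessary. This gives no lower bound for guarding, since a guard may see many pieces.

The lower bound for guarding is due to Seidel (see O'Rourke \cite[Chapter 10]{ORourke}). He pushes three families of almost touching bars, parallel to the three axes, into a cube. With $\Theta(n)$ bars this produces $\Theta(n^{3/2})$ almost closed cells, and $\Omega(n^{3/2})$ guards are needed to see their centers. For orthogonal polyhedra Seidel's bound is tight, by the binary space partitions of Paterson and Yao \cite{PY92}. For general polyhedra, to our knowledge, neither exponent has been improved. Much of the later work has studied stronger guards, such as whole edges \cite{EdgeGuards,Viglietta}.

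\subsection{Art gallery variants}

We use the names from \cite{AlmostConvex,Stade}, applied to polyhedra.

\begin{definition}
Let $X,Y\in\{\text{Vertex},\text{Boundary},\text{Point}\}$, where the three words stand for the vertex set of $P$, the boundary of $P$, and all of $P$. In the \emph{X-Y variant}, guards are chosen from the set named by $X$ and have to see the set named by $Y$.
\end{definition}

\Cref{tab:variants} gives the worst-case number of guards for each variant.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
Variant & Lower bound & Upper bound\\
\hline
X-Vertex & $\Omega(n)$ & $O(n)$\\
X-Boundary & $\Omega(n)$ & $O(n)$\\
Vertex-Point & can be impossible \cite{ORourke} & ---\\
Boundary-Point & $\Omega(n^2)$ \textbf{[this paper]} & $O(n^2)$ \cite{Chazelle}\\
Point-Point & $\Omega(n^2)$ \textbf{[this paper]} & $O(n^2)$ \cite{Chazelle}\\
\hline
\end{tabular}
\caption{Guarding a polyhedron with $n$ edges.}
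\label{tab:variants}
\end{table}

The first two rows are elementary. Every face can be triangulated without adding vertices, so the vertices see the whole boundary. Conversely, a prism over Chv\'atal's comb needs $\Omega(n)$ guards just to see its vertices. The third row holds because Seidel's polyhedron contains points that see no vertex.

\subsection{Our results}

We close the gap in the last two rows.

\begin{theorem}\label{thm:main}
In both the point-point and the boundary-point variant, the largest number of guards required by a polyhedron with at most $n$ edges is $\Theta(n^2)$.

More precisely, for every $m\ge1$ there is a polyhedron that is homeomorphic to a ball, has fewer than $96m$ edges, has integer coordinates of magnitude $O(m^{10})$, and requires at least $m^2/2$ guards.
\end{theorem}

Together with \Cref{thm:chazelle}, this also shows that the worst case in terms of reflex edges is $\Theta(r^2)$. Covering a polyhedron by star-shaped sets is therefore, in the worst case, as expensive as partitioning it into convex sets, up to a constant factor.

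Like Chazelle's lower bound for convex partitions, our construction is built along the two families of lines on the surface $z=xy$. Like Seidel's, it uses long bars to hide many points at once. The difference is that we do not enclose the hidden points. Each of them can be seen from along a line that runs the whole length of the polyhedron. We use the twisting of the surface to make these lines of sight so thin that no two of them overlap.

The method continues to work in higher dimensions. There we take the gallery to be a box with convex holes.

\begin{theorem}\label{thm:high}
Fix $k\ge0$ and let $d=4k+3$. For all large $n$, there are at most $n$ pairwise disjoint convex polytopes inside a box in $\rr^d$, each with $O(d)$ facets, such that the box with their interiors removed requires $\Omega(n^{3-1/(k+1)})$ guards.
\end{theorem}

For example, $\Omega(n^{5/2})$ guards can be necessary in $\rr^7$. We are not aware of an earlier superquadratic bound in any dimension. For $k\ge1$ our bound does not match the upper bound $O(n^{d-1})$ that follows from \cite{PY90}.

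Finally, we show that the exponent $3/2$ cannot be exceeded if a small part of the gallery may go unseen.

\begin{theorem}\label{thm:volume}
Let $P\subset\rr^3$ be a polyhedron with $n$ edges and convex hull $K$, and let $0<\varepsilon<\frac12$. There are $O\big((n/\varepsilon)^{3/2}\log(1/\varepsilon)\big)$ guards that see all of $P$ except a set of volume at most $\varepsilon\vol(K)$.
\end{theorem}

\Cref{sec:corridor} introduces a polyhedron called the corridor and analyzes its lines of sight. In \Cref{sec:arranging} we thread bars through the corridor and prove \Cref{thm:main}. \Cref{thm:high,thm:volume} are proved in \Cref{sec:high,sec:volume}.

\section{The corridor}\label{sec:corridor}

We write $x(p),y(p),z(p)$ for the coordinates of a point $p$. When a segment $pq$ is under discussion, $\Delta x=x(q)-x(p)$ and $\Delta y=y(q)-y(p)$.

Fix an integer $m\ge1$ and an even integer $M\ge20(m+1)$. In particular, $M\ge40$. The construction uses five small lengths:
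\[
s=M^{-4},\qquad L=M^{-5},\qquad \sigma=M^{-6},\qquad \eta=M^{-7},\qquad \delta=M^{-8}.
\]

\subsection{Heights}

The \emph{height} of a point is its signed vertical distance from the surface $z=xy$:
\[
h(p)=z(p)-x(p)y(p).
\]
Along a line, the height is a quadratic function.

\begin{lemma}\label{lem:height}
If $h(p)=0$ and $w=p+u(q-p)$, then
\[
h(w)=u\,h(q)+u(1-u)\,\Delta x\,\Delta y.
\]
\end{lemma}

\begin{proof}
Both sides are polynomials in $u$ of degree at most $2$ in which $u^2$ has coefficient $-\Delta x\,\Delta y$. They agree at $u=0$ and at $u=1$.
\end{proof}

\subsection{Rooms and doors}

Let $y_0<y_1<\dots<y_N$ be the $6m$ numbers
\[
5j-2,\quad 5j-1,\quad 5j-s,\quad 5j+s,\quad 5j+1,\quad 5j+2\qquad(1\le j\le m).
\]
Thus $N=6m-1$, $y_0=3$ and $y_N=5m+2$. For $1\le\ell\le N$, the \emph{room} $T_\ell$ is the convex polytope defined by
\[
\tfrac12\le x\le M,\qquad y_{\ell-1}\le y\le y_\ell,\qquad xy_{\ell-1}-\eta\le z\le xy_\ell+\eta.
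\]
The \emph{corridor} $C$ is the union of the rooms. The $m$ rooms with $5j-s\le y\le 5j+s$ are called \emph{narrow}. Consecutive rooms meet in a \emph{door}
\[
T_\ell\cap T_{\ell+1}=\{\tfrac12\le x\le M,\ y=y_\ell,\ |h|\le\eta\}.
\]
\Cref{fig:sections} (left) shows a cross-section.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.85]
\filldraw[fill=gray!15]
(0,-0.1)--(1,-0.1)--(1,0.9)--(2,0.9)--(2,1.9)--(2.5,1.9)--(2.5,2.4)--(3.5,2.4)--(3.5,3.4)--(4.5,3.4)--(4.5,4.6)--(3.5,4.6)--(3.5,3.6)--(2.5,3.6)--(2.5,2.6)--(2,2.6)--(2,2.1)--(1,2.1)--(1,1.1)--(0,1.1)--cycle;
\draw[dashed] (0,0)--(4.5,4.5);
\fill[red] (2.25,2.25) circle (2pt);
\draw[->] (3.2,0.2)--(4,0.2) node[right] {$y$};
\draw[->] (3.2,0.2)--(3.2,1) node[above] {$z$};
\begin{scope}[shift={(6.5,2.8)}]
\filldraw[fill=gray!15] (0,-1) rectangle (6,1);
\foreach \c in {1,3,5}{
\fill[red!25] (\c,0)--(\c-0.6,1)--(\c+0.6,1)--cycle;
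\fill[red!25] (\c,0)--(\c-0.6,-1)--(\c+0.6,-1)--cycle;
\draw[very thick] (\c-0.15,-0.25)--(\c-0.15,0.25);
\draw[very thick] (\c+0.15,-0.25)--(\c+0.15,0.25);
\fill[red] (\c,0) circle (2pt);
}
\draw[->] (0.3,-2.6)--(1.1,-2.6) node[right] {$x$};
\draw[->] (0.3,-2.6)--(0.3,-1.8) node[above] {$h$};
\end{scope}
\end{tikzpicture}
\caption{Two schematic cross-sections. Left: five rooms in a plane of constant $x$, with the narrow room in the middle. The dashed line $h=0$ passes through every door. Right: a narrow room in the plane $y=5j$, after the bars of \Cref{sec:arranging} have been added. Each witness lies between two bars, and the room is too low for the wedges seen by different witnesses to meet.}
\label{fig:sections}
\end{figure}

The faces of $C$ that do not lie in one of the planes $x=\frac12$, $x=M$, $y=y_0$, $y=y_N$ are its \emph{side faces}.

\begin{lemma}\label{lem:corridor}
The corridor has the following properties.
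\begin{enumerate}
\item[(a)] It is a polyhedron homeomorphic to a ball, with $12N$ edges. It has $4N-2$ side faces, each a convex quadrilateral.
\item[(b)] Every point with $\frac12<x<M$, $y_0<y<y_N$ and $|h|<\eta$ is an interior point of $C$. On the side faces, $|h|\ge\eta$.
\item[(c)] If a segment in $C$ has endpoints strictly on opposite sides of a plane $y=y_\ell$, then it crosses this plane at a point with $|h|\le\eta$.
\item[(d)] In a narrow room, $|h|\le3sM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For fixed $x\in[\frac12,M]$, the cross-section of each room is an axis-parallel rectangle. Since $x>0$, the tops of these rectangles strictly increase with $\ell$, and so do the bottoms. Consecutive rectangles share a segment of length $2\eta$. The cross-section of $C$ is therefore a simple polygon with $4N$ edges. Its vertices are affine functions of $x$, and each edge stays in a fixed plane of the form $y=y_\ell$ or $z=xy_\ell\pm\eta$, where it sweeps out a trapezoid. So $C$ is combinatorially a prism over a $4N$-gon.

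(b) If such a point has $y_{\ell-1}\le y\le y_\ell$, then $xy_{\ell-1}-\eta<z<xy_\ell+\eta$, so it lies in $T_\ell$. These points form an open set, so they are interior to $C$. It follows that $|h|\ge\eta$ on the relative interior of each side face, and hence on the whole face.

(c) The crossing point is a limit of points of $T_\ell$ and also of points of $T_{\ell+1}$, so it lies in the door.

(d) The defining inequalities give $|h|\le2sx+\eta\le3sM$.
\end{proof}

\subsection{Lines of sight}

A \emph{base point} is a point $p\in C$ with $h(p)=0$ and $y(p)=5j$ for some $1\le j\le m$. It lies in the middle of a narrow room. The next two lemmas describe what a base point can see. First, a line of sight that goes far in the $y$-direction hardly moves in the $x$-direction.

\begin{lemma}\label{lem:long}
Let $p$ be a base point and let $pq\subset C$. If $|\Delta y|>2$, then $|\Delta x|<\sigma/2$.
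\end{lemma}

\begin{proof}
For $t=1,2$, let $q_t$ be the point of $pq$ with $|y(q_t)-y(p)|=t$. By \Cref{lem:corridor}(c), $|h(q_t)|\le\eta$. The point $q_1$ is the midpoint of $pq_2$, and the product of the $x$- and $y$-components of $q_2-p$ is $4\Delta x/\Delta y$. Applying \Cref{lem:height} to $pq_2$ with $u=\frac12$ gives
\[
h(q_1)=\tfrac12h(q_2)+\frac{\Delta x}{\Delta y}.
\]
Hence $|\Delta x|\le\frac32\eta|\Delta y|$. Since $|\Delta y|\le5m-1<M/4$, we get $|\Delta x|<\frac38M\eta<\sigma/2$.
\end{proof}

Second, a line of sight that goes far in the $x$-direction must start out very close to the surface.

\begin{lemma}\label{lem:short}
Let $p$ be a base point and let $pq\subset C$, with $|\Delta y|\le2$ and $|\Delta x|\ge\frac14$. Then every point $w\in pq$ with $|x(w)-x(p)|\le L$ satisfies
\[
|h(w)|<\eta/2\qquad\text{and}\qquad|y(w)-y(p)|\le s.
\]
\end{lemma}

\begin{proof}
Write $w=p+u(q-p)$. Then $u|\Delta x|\le L$, so $u\le4L$. We will use $Ls=\eta/M^2$ and $L/s=1/M$.

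Suppose first that $|\Delta y|\le s$, so that the second conclusion is clear. All points of $pq$ other than $q$ lie in the narrow room containing $p$, and so does $q$, because the room is closed. By \Cref{lem:height} and \Cref{lem:corridor}(d),
\[
|h(w)|\le u|h(q)|+u|\Delta x||\Delta y|\le12LsM+Ls=\eta\left(\frac{12}{M}+\frac1{M^2}\right)<\frac\eta2.
\]

Now suppose that $s<|\Delta y|\le2$. Let $q'$ be the point of $pq$ with $|y(q')-y(p)|=s$. By \Cref{lem:corridor}(c), $|h(q')|\le\eta$. We have $w=p+u'(q'-p)$, where
\[
u'=\frac{u|\Delta y|}{s}\le\frac{8L}{s}=\frac8M\le\frac15.
\]
In particular $w$ lies on $pq'$, which gives the second conclusion. Also $u'|x(q')-x(p)|=|x(w)-x(p)|\le L$. Applying \Cref{lem:height} to $pq'$ gives
\[
|h(w)|\le u'|h(q')|+Ls\le\frac\eta5+\frac\eta{M^2}<\frac\eta2.\qedhere
\]
\end{proof}

\section{Arranging the polyhedron}\label{sec:arranging}

In this section, $M=20(m+1)$.

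\subsection{Threading the bars}

By \Cref{lem:short}, an obstacle low enough to fit through the doors can still block the view in the $x$-direction. For each of the $2m$ numbers $\xi\in\{i,\ i+L:1\le i\le m\}$, define the \emph{bar} $R_\xi$ by
\[
|x-\xi|\le\delta,\qquad 3\le y\le5m+1,\qquad |z-\xi y|\le\eta/2.
\]
Each bar is a parallelepiped. Our gallery $P$ is the closure of $C\setminus\bigcup_\xi R_\xi$.

\begin{lemma}\label{lem:polyhedron}
$P$ is a polyhedron homeomorphic to a ball, with $96m-12$ edges. After scaling by $M^8$, its vertices have integer coordinates of magnitude at most $M^{10}$.
\end{lemma}

\begin{proof}
The bars are pairwise disjoint because their $x$-ranges are disjoint, and these ranges lie in $(\frac12,M)$. On a bar,
\begin{equation}\label{eq:bar}
|h|\le|z-\xi y|+|x-\xi|\,y\le\frac\eta2+\delta(5m+1)<\frac{3\eta}4.
\end{equation}
By \Cref{lem:corridor}(b), each bar lies in the interior of $C$, apart from its facet in the plane $y=3$. By \eqref{eq:bar}, that facet lies in the relative interior of the face of $C$ in this plane. The other end of the bar is free.

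So the boundary of $P$ is obtained from the boundary of $C$ by replacing $2m$ disjoint disks with $2m$ other disjoint disks. It is a polyhedral sphere, and hence bounds a ball. Each bar adds $12$ edges, for a total of $12N+24m=96m-12$.

Since $M$ is even, the defining equations show that every vertex coordinate is an integer multiple of $M^{-8}$. Every coordinate lies between $0$ and $M^2$.
\end{proof}

\subsection{Placing the witnesses}

For $1\le i,j\le m$, the \emph{witness} $p_{ij}$ is the base point with
\[
x(p_{ij})=i+j\sigma,\qquad y(p_{ij})=5j.
\]
Since $L=M\sigma$, its $x$-coordinate lies in $[i+\sigma,\ i+L-\sigma]$. As $\delta<\sigma$, the witness lies strictly between the bars $R_i$ and $R_{i+L}$, and it is an interior point of $P$. The offsets $j\sigma$ ensure that the $x$-coordinates of any two witnesses differ by at least $\sigma$.

\begin{lemma}\label{lem:two}
No point of $P$ sees more than two witnesses.
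\end{lemma}

\begin{proof}
Fix $q\in P$. Call a witness $p_{ij}$ \emph{far} if $|y(q)-5j|>2$, and \emph{near} otherwise.

If $q$ sees a far witness $p$, then $|x(q)-x(p)|<\sigma/2$ by \Cref{lem:long}. At most one witness satisfies this inequality.

Suppose that $q$ sees a near witness $p=p_{ij}$. We claim that $|x(q)-x(p)|<\frac14$. If not, then $pq$ meets the plane $x=\xi$, for $\xi=i$ or $\xi=i+L$, at a point $w$ with $|x(w)-x(p)|\le L$. By \Cref{lem:short},
\[
|z(w)-\xi y(w)|=|h(w)|<\eta/2\qquad\text{and}\qquad|y(w)-5j|\le s.
\]
So $w$ is an interior point of $R_\xi$ and is not in $P$. This contradiction proves the claim.

It follows that $|x(q)-i|<\frac12$ and $|y(q)-5j|\le2$. These inequalities hold for at most one pair $(i,j)$. So $q$ sees at most one far witness and at most one near witness.
\end{proof}

\subsection{Final verification}

\begin{proof}[Proof of \Cref{thm:main}]
By \Cref{lem:two}, at least $m^2/2$ guards are needed to see the $m^2$ witnesses. The other properties of the example are given by \Cref{lem:polyhedron}. Taking $m=\lfloor n/96\rfloor$ proves the lower bound $\Omega(n^2)$ for both variants.

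For the upper bound, take any polyhedron with $n$ edges and partition it into $O(n^2)$ convex pieces using \Cref{thm:chazelle}. It suffices to find, for each piece $A$, a boundary point that sees all of $A$. Let $g$ be a point of the boundary of the polyhedron nearest to $A$, at distance $\rho\ge0$. The set of points within distance $\rho$ of $A$ is convex, lies in the polyhedron, and contains both $A$ and $g$. So $g$ sees all of $A$.
\end{proof}

\subsection{General position}

The lower bound does not depend on any exact alignment of the vertices. We state the reason in a form that will be used again in \Cref{sec:high}.

\begin{lemma}\label{lem:stable}
Let $A\subset\rr^d$ be compact, and let $p_1,\dots,p_t\in A$ be such that no point sees three of them within $A$. Then there is an $\varepsilon>0$ with the following property. If $|p_i'-p_i|\le\varepsilon$ for all $i$, then no point sees three of the $p_i'$ within the closed $\varepsilon$-neighborhood of $A$.
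\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\varepsilon\to0$. Pass to a subsequence in which the three indices are fixed and the viewing points converge to a point $q$. The three segments converge to segments from $q$ to three of the $p_i$, and these lie in $A$ because $A$ is closed.
\end{proof}

Triangulate the boundary of $P$ without adding vertices, and move each vertex by a sufficiently small amount. The result bounds a polyhedron with $O(m)$ edges that contains the witnesses and lies in the $\varepsilon$-neighborhood of $P$. By \Cref{lem:two,lem:stable}, it still requires $m^2/2$ guards. The lower bound therefore holds for polyhedra with triangular faces and no four vertices coplanar.

\section{Higher dimensions}\label{sec:high}

Fix $k\ge0$ and let $d=4k+3$. Constants in this section may depend on $k$. We combine $2k+1$ corridors that share their $x$-coordinate, so that each pair of bars hides $m^{2k+1}$ witnesses. The resulting region has too many faces, but we will be able to imitate its boundary with only $O(m^{k+1})$ convex holes.

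Choose $M$ as in \Cref{sec:corridor}, with the additional requirement that $M>m^{2k+1}$.

\subsection{A product of corridors}

Give $\rr^d$ the coordinates $x$ and $y^\alpha,z^\alpha$, where $\alpha$ ranges over the integers modulo $2k+1$. Let $\pi_\alpha:\rr^d\to\rr^3$ be the projection onto $(x,y^\alpha,z^\alpha)$. Define a box $B$ and a region $Q\subset B$ by
\begin{align*}
B&=\{\tfrac12\le x\le M,\ \ 3\le y^\alpha\le5m+2,\ \ 0\le z^\alpha\le M^2\ \text{ for all }\alpha\},\\
Q&=\{v\in\rr^d:\pi_\alpha(v)\in C\text{ for all }\alpha\}.
\end{align*}
For $\xi\in\{i,\ i+L:1\le i\le m^{k+1}\}$, the bar $R_\xi$ is now defined by
\[
|x-\xi|\le\delta,\qquad 4\le y^\alpha\le5m+1,\qquad|z^\alpha-\xi y^\alpha|\le\eta/2\qquad\text{for all }\alpha.
\]
The bars are pairwise disjoint. By \eqref{eq:bar} and \Cref{lem:corridor}(b), they lie in the interior of $Q$. Let $Q^*$ be $Q$ with the interiors of the bars removed.

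Number the tuples $J=(J_\alpha)\in\{1,\dots,m\}^{2k+1}$ by $t(J)\in\{1,\dots,m^{2k+1}\}$. For each tuple $J$ and each $1\le i\le m^{k+1}$, define a witness by
\[
x=i+t(J)\sigma,\qquad y^\alpha=5J_\alpha,\qquad z^\alpha=xy^\alpha.
\]
There are $m^{3k+2}$ witnesses. Since $t(J)\le M-1$, each lies strictly between $R_i$ and $R_{i+L}$, and their $x$-coordinates differ by at least $\sigma$. Every projection $\pi_\alpha$ takes a witness to a base point.

\begin{lemma}\label{lem:twohigh}
No point sees more than two witnesses within $Q^*$.
\end{lemma}

\begin{proof}
Suppose that $q$ sees the witness $p$ with indices $i$ and $J$. Then $\pi_\alpha(pq)\subset C$ for every $\alpha$. If $|y^\alpha(q)-5J_\alpha|>2$ for some $\alpha$, then \Cref{lem:long} gives $|x(q)-x(p)|<\sigma/2$. For a given $q$, this holds for at most one witness.

Otherwise $|y^\alpha(q)-5J_\alpha|\le2$ for all $\alpha$, so $q$ determines $J$. If $|x(q)-x(p)|\ge\frac14$, then $pq$ meets the hyperplane $x=\xi$, for $\xi=i$ or $\xi=i+L$, at a point $w$ with $|x(w)-x(p)|\le L$. Applying \Cref{lem:short} in each projection shows that $w$ is interior to $R_\xi$, which is impossible. So $|x(q)-i|<\frac12$, and $q$ also determines $i$.
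\end{proof}

Using \Cref{lem:stable}, we now move the witnesses slightly so that their coordinates, taken all together, are algebraically independent over $\qq$. They remain in the interior of $Q^*$, and \Cref{lem:twohigh} remains true.

\subsection{Covering the boundary by walls}

Choose an index $\alpha$, a side face $F$ of $C$, and $k$ rooms $T_{\ell_1},\dots,T_{\ell_k}$. These determine a \emph{wall}
\[
W=\{v\in B:\ \pi_\alpha(v)\in F,\ \ \pi_{\alpha+e}(v)\in T_{\ell_e}\text{ for }1\le e\le k\}.
\]
A wall is constrained in only $k$ of the other $2k$ projections. This cyclic pattern extends the way in which Seidel's three families of bars avoid one another.

\begin{lemma}\label{lem:walls}
There are $O(m^{k+1})$ walls, and they have the following properties.
\begin{enumerate}
\item[(a)] Each wall is a $(d-1)$-dimensional convex polytope with $O(d)$ facets and rational vertices. It is disjoint from the bars and from the interior of $Q$.
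\item[(b)] The relative interiors of the walls are pairwise disjoint and lie in the interior of $B$.
\item[(c)] If $p$ is interior to $Q$, $q\in B$ and $pq\not\subset Q$, then $pq$ meets a wall at a point other than $p$ and $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of walls is $(2k+1)(4N-2)N^k$.

(a) For each $x\in[\frac12,M]$, the cross-section of $W$ is a product of one segment and $2k$ rectangles, so $W$ has dimension $1+1+4k=d-1$. It is defined by $O(d)$ rational linear constraints. Since $\pi_\alpha(W)$ lies in the boundary of $C$, the wall misses the interior of $Q$, which contains the bars.

(b) By the same description, a point $v$ in the relative interior of $W$ is interior to $B$, has $\pi_\alpha(v)$ in the relative interior of $F$, and has $\pi_{\alpha+e}(v)$ in the interior of $T_{\ell_e}$ for $1\le e\le k$. So two different walls with the same index $\alpha$ have disjoint relative interiors.

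Now let $W$ and $W'$ have different indices $\alpha$ and $\alpha'$. After exchanging the two walls if necessary, $\alpha'=\alpha+e$ for some $1\le e\le k$. Then $\pi_{\alpha'}$ takes the relative interior of $W$ into the interior of $C$, and takes $W'$ into the boundary of $C$.

(c) Let $w$ be the last point of $pq$ such that $pw\subset Q$. Then $w\ne p,q$, so $w$ is interior to $B$. Some $\pi_\alpha(w)$ is a boundary point of $C$, and because $w$ is interior to $B$, this point lies on a side face. Every other projection of $w$ lies in some room. So $w$ lies on a wall.
\end{proof}

\subsection{Separating the walls}

For $0<\tau<1$, shrink each wall by the factor $1-\tau$ about its centroid. By \Cref{lem:walls}, the shrunken walls are pairwise disjoint compact sets in the interior of $B$ that avoid the bars and the witnesses. Thicken each of them on both sides into a prism, thin enough to keep these properties. Let $P_\tau$ be $B$ with the interiors of the prisms and bars removed. It has $O(m^{k+1})$ holes.

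Shrinking opens cracks between the walls. We show that a guard can use these cracks to see only a bounded number of additional witnesses.

\begin{lemma}\label{lem:cracks}
For sufficiently small $\tau$, no point of $P_\tau$ sees more than $d+2$ witnesses.
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence $\tau\to0$ with points $q_\tau\in P_\tau$ that each see $d+3$ witnesses. By passing to a subsequence, we can assume that these witnesses are always the same and that $q_\tau\to q\in B$.

For each of these witnesses $p$, the segment $pq$ avoids the interiors of the bars, since the segments $pq_\tau$ do. By \Cref{lem:twohigh}, at most two of the segments $pq$ lie in $Q$. So at least $d+1$ of the witnesses have $pq\not\subset Q$.

Let $p$ be one of them. By \Cref{lem:walls}(c), $pq$ meets a wall $W$ at a point $w\ne p,q$. The hyperplane spanned by $W$ is rational, so it does not contain $p$, and $pq$ crosses it transversally. If $w$ were in the relative interior of $W$, then for small $\tau$ the segment $pq_\tau$ would cross the relative interior of the shrunken wall, and so would leave $P_\tau$. Hence $w$ lies in the rational $(d-2)$-flat $\Phi$ spanned by some facet of $W$.

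We have $q\notin\Phi$, as otherwise $p$ would also lie in $\Phi$. So $\Phi$ and $q$ span a hyperplane, and this hyperplane contains $p$. It is defined over the field $\qq(q)$ generated by the coordinates of $q$. Thus the coordinates of $p$ satisfy a nontrivial affine equation over $\qq(q)$.

This holds for $d+1$ witnesses. The field generated by their coordinates and those of $q$ therefore has transcendence degree at most
\[
d+(d+1)(d-1)<(d+1)d.
\]
This contradicts the algebraic independence of the $(d+1)d$ coordinates of these witnesses.
\end{proof}

\begin{proof}[Proof of \Cref{thm:high}]
Take $m=\Theta(n^{1/(k+1)})$ such that $P_\tau$ has at most $n$ holes. For small $\tau$, \Cref{lem:cracks} shows that $P_\tau$ requires at least $m^{3k+2}/(d+2)=\Omega(n^{3-1/(k+1)})$ guards.
\end{proof}

\section{Seeing most of the volume}\label{sec:volume}

We return to three dimensions. The points that are hard to guard in \Cref{sec:arranging} occupy a tiny part of the convex hull. We now show that this is unavoidable, by comparing a polyhedron with its planar sections. Write $V(p)$ for the set of points that see $p$.

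\begin{lemma}\label{lem:smallview}
Let $P$ be a polyhedron with $n$ edges contained in the unit ball. For every $v>0$, the set $S=\{p\in P:\vol V(p)\le v\}$ has volume at most $32nv^{2/3}$.
\end{lemma}

\begin{proof}
For a unit vector $\nu$, let $a(p,\nu)$ be the area of the intersection of $V(p)$ with the plane through $p$ normal to $\nu$. The set $V(p)$ is star-shaped about $p$. Let $\rho$ be its radial function, evaluated in a uniformly random direction, so that $\vol V(p)=\frac{4\pi}3\mathbb E[\rho^3]$. For $p\in S$ and uniformly random $\nu$,
\[
\mathbb E[a(p,\nu)]=\pi\,\mathbb E[\rho^2]\le\pi\,\mathbb E[\rho^3]^{2/3}\le\pi\left(\frac{3v}{4\pi}\right)^{2/3}\le2v^{2/3}.
\]
By Markov's inequality, $a(p,\nu)\le4v^{2/3}$ with probability at least $\frac12$. By Fubini's theorem, there is a fixed $\nu$ for which the set $S_\nu=\{p\in P:a(p,\nu)\le4v^{2/3}\}$ has volume at least $\frac12\vol(S)$.

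Consider a plane normal to $\nu$ that contains no vertex of $P$. It meets $P$ in disjoint polygons, possibly with holes, that have at most $n$ vertices in total. These can be divided into at most $2n$ triangles. A point sees the whole of any triangle containing it, so $S_\nu$ meets only triangles of area at most $4v^{2/3}$. The section of $S_\nu$ thus has area at most $8nv^{2/3}$. Integrating over an interval of length $2$ gives $\vol(S_\nu)\le16nv^{2/3}$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:volume}]
Invertible affine maps preserve visibility and ratios of volumes. By John's ellipsoid theorem, we can assume that $K$ lies in the unit ball and contains a ball of radius $\frac13$. Set
\[
v=\left(\frac{\varepsilon\vol(K)}{64n}\right)^{3/2}=\Theta\big((\varepsilon/n)^{3/2}\big).
\]
By \Cref{lem:smallview}, the points with $\vol V(p)\le v$ have total volume at most $\frac\varepsilon2\vol(K)$.

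Place $\lceil v^{-1}\vol(K)\ln(2/\varepsilon)\rceil$ guards independently and uniformly at random in $P$. A point with $\vol V(p)>v$ is missed by all of them with probability at most $\varepsilon/2$. The expected unseen volume is therefore at most $\varepsilon\vol(K)$, and some placement achieves this bound.
\end{proof}

\section{Conclusions}

In the plane, the point-boundary and boundary-point variants have the same complexity \cite{AAM,Stade}, and both need $\Theta(n)$ guards in the worst case. In three dimensions their worst cases are $\Theta(n)$ and $\Theta(n^2)$. Allowing the guards to leave the boundary does not improve the quadratic bound.

The number two in \Cref{lem:two} cannot be lowered for our example. The line $h=0$, $x=x(p_{ij})$ passes through every narrow room, and in each of them it is seen by the witness between the same two bars. We do not know whether a polyhedron can contain $\Omega(n^2)$ points with pairwise disjoint visibility regions.

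The correct exponent remains unknown in every dimension $d\ge4$. \Cref{thm:high} shows that it exceeds $2$ for $d=7$, but our exponents are all less than $3$. It would be interesting to know whether the exponent grows without bound as $d$ increases.

\end{document}
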